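\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Vol}{{\rm Vol}}
\newcommand{\vtet}{v_{\rm tet}}
\newcommand{\voct}{v_{\rm oct}}
\newcommand{\LL}{\mathcal L}
\newcommand{\N}{\mathcal N}
\newcommand{\OO}{\mathcal O}
\newcommand{\hh}{\mathfrak h}
\newcommand{\kk}{\mathfrak k}
\newcommand{\tX}{\widetilde X}
\newcommand{\toF}{\stackrel{\rm F}{\to}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{question}[theorem]{Question}

\title{Volume density of alternating links}
\author{Claude}
\date{Autonomous unpublished manuscript}

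\begin{document}

\begin{abstract}
We prove the Volume Density Conjecture of Champanerkar, Kofman and Purcell for every biperiodic alternating link. More generally, we show that the volume per crossing of hyperbolic alternating links converges whenever their diagrams have a Benjamini--Schramm limit with finite faces, and that the condition on faces cannot be dropped. It follows that the volume of a random prime alternating link obeys a law of large numbers, which proves a conjecture of Obeidin. All of these results rest on a version of the volume inequality for representations that tolerates defects at a small proportion of the crossings.
\end{abstract}

\maketitle

\section{Introduction}

The volume of a hyperbolic alternating link is determined by its diagram up to a bounded factor, by work of Lackenby \cite{lackenby}. Exact asymptotics are much harder to obtain. Champanerkar, Kofman and Purcell conjectured that if the diagrams of alternating links $K_n$ look more and more like a biperiodic alternating link $\LL$, then the volume per crossing of $K_n$ tends to that of the quotient link $L\subset T^2\times I$ \cite[Conjecture 6.5]{ckp:bal}. This is the \emph{Volume Density Conjecture}.

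They proved it for the square weave \cite{ckp:gmax} and the triaxial link \cite{ckp:bal}, for diagrams $K_n$ with no cycle of tangles, and returned to these two cases in \cite{ckp:right}. Kwon proved an analogue for fully augmented links \cite{kwon}. These arguments compare the link complement with right-angled polyhedra, so they need the limit to be built from such polyhedra. Among semi-regular links, only the two above are right-angled \cite[Theorem 5.1]{ckp:bal}. As far as we know, the conjecture has been open for every other biperiodic alternating link.

In this paper we give a lower bound on volume that needs no explicit hyperbolic structure. It holds uniformly for all hyperbolic alternating links; see Theorem~\ref{Thm:main}. It has the following consequences.

\subsubsection*{Volume Density Conjecture.}
For every biperiodic alternating link $\LL$ with hyperbolic quotient $L$, and all hyperbolic alternating links $K_n$ that F{\o}lner converge to $\LL$,
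\[ \lim_{n\to\infty}\frac{\vol(K_n)}{c(K_n)}=\frac{\vol((T^2\times I)-L)}{c(L)}. \]
Bigons and cycles of tangles are allowed. See Theorem~\ref{Thm:VDC}.

\subsubsection*{Local limits.}
Periodicity is not needed for convergence. If the diagrams of $K_n$ converge in the sense of Benjamini and Schramm \cite{bs} to a limit with finite faces, then $\vol(K_n)/c(K_n)$ converges to a number that depends only on the limit. This is false if infinite faces are allowed. See Theorem~\ref{Thm:local} and Proposition~\ref{Prop:sharp}.

\subsubsection*{Random alternating links.}
Obeidin \cite{obeidin} bounded the expected volume of a random prime alternating diagram between two linear functions of the crossing number, and conjectured that the expected volume per crossing converges. We prove this, along with convergence in probability. See Theorem~\ref{Thm:random}.

\medskip

The proof combines several known tools: the nonpositively curved square complex of an alternating link (see \cite{bh,sakuma-yokota,sakai-sakuma}), Thurston's smeared cycles \cite{thurston}, and Sageev's description of vertices by half-spaces \cite{sageev}. The idea of studying efficient cycles through their intersections with an essential surface goes back to Agol \cite{agol}. The main new step is a random subdivision, which turns a smeared cycle into one whose simplices are short in the square complex, at almost no cost in norm.

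\subsection{Organization}
Section~\ref{sec:squares} sets up the square complex and states the main inequality. In Section~\ref{sec:efficient}, we construct efficient cycles whose simplices have bounded average size. In Section~\ref{sec:subdivision}, we subdivide them and prove the inequality. Section~\ref{sec:VDC} proves the Volume Density Conjecture, and Section~\ref{sec:local} treats local limits and random links.

\section{Square complexes and labelings}\label{sec:squares}

In Sections \ref{sec:squares}--\ref{sec:subdivision}, $K$ is a hyperbolic link in $S^3$ with a reduced alternating diagram having $c$ crossings. The diagram is connected and prime \cite{menasco}. Write $S^3-K=\HH^3/\Gamma$. The letter $C$ denotes absolute constants, and $\vtet$ and $\voct$ are the volumes of the regular ideal tetrahedron and octahedron.

The checkerboard surfaces cut $S^3-K$ into an upper and a lower polyhedron. The dual spine $X$ is the \emph{Dehn complex}. It has two vertices, an edge for each face, oriented from the upper vertex to the lower one, and a square for each crossing. Let $f_1,\dots,f_4$ be the faces at a crossing in cyclic order, with $f_1$ and $f_2$ separated by the overstrand. Then the square has boundary $f_1f_2^{-1}f_3f_4^{-1}$. We use three standard facts; for the first two see \cite[Chapter II.5]{bh}, \cite{sakuma-yokota} and \cite[Section 6]{sakai-sakuma}.

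\begin{enumerate}
\item[(X1)] Both vertex links of $X$ are copies of the dual graph of the diagram, which is simple and bipartite. So the universal cover $\tX$ is CAT(0). Its hyperplanes correspond to the lifts of the checkerboard surfaces to $\HH^3$, and two hyperplanes cross exactly when the lifts meet. The hyperplanes of each color are dual to a tree, and $\tX$ embeds isometrically in the product $T_1\times T_2$ of these trees, for the $\ell^1$ metric $d$. Hyperplanes are the preimages of midpoints of edges of $T_1$ and $T_2$.
\item[(X2)] The checkerboard surfaces cut each cusp torus into a grid, whose dual square tiling maps to $X$. Each vertex link of the tiling maps to the $4$--cycle of faces around a crossing, which is an induced subgraph of the dual graph. Hence each lift of a cusp gives a convex subcomplex $F\cong\R^2$ of $\tX$, which we call a \emph{flat}. The meridian translates $F$ along a diagonal of its squares. Each square lies in two flats, one for each end of its crossing arc.
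\item[(X3)] Both checkerboard surfaces are quasifuchsian \cite[Theorem 1.9]{adams}; see also \cite{fkp}. Their Euler characteristics sum to $2-c$.
\end{enumerate}

Let $\widehat X$ be obtained from $\tX$ by attaching a cone to each flat. The cone point of $F$ is also denoted by $F$. The two pyramids on a square form an octahedron, and $\widehat X/\Gamma$ is the usual decomposition of the link complement with one octahedron per crossing. Let $\OO$ be the sum of these octahedra, oriented by $S^3$. Every cellular $3$--cycle of $\widehat X/\Gamma$ is a multiple of $\OO$.

\begin{definition}
A \emph{labeling} assigns an element $g_f\in{\rm PSL}(2,\mathbb C)$ to each face $f$. It is \emph{valid} at a crossing if
\begin{equation}\label{eq:relation}
g_{f_1}g_{f_2}^{-1}g_{f_3}g_{f_4}^{-1}=1,
\end{equation}
and $g_{f_1}g_{f_2}^{-1}$ and $g_{f_2}^{-1}g_{f_3}$ are parabolic.
\end{definition}

Labelings are a variant of the shadow colorings of \cite{inoue-kabaya}. Suppose \eqref{eq:relation} holds at every square of a simply connected subcomplex of $\tX$. Then there are \emph{frames} $k(q)\in{\rm PSL}(2,\mathbb C)$ at its vertices with $k(q')=k(q)g_f$ for each oriented edge from $q$ to $q'$ over $f$. They are unique up to a common left multiplication. We \emph{develop} the subcomplex by placing $q$ at $k(q)\cdot\infty\in\partial\HH^3$.

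Now take a square over a valid crossing $x$, and a flat $F$ containing it. If the meridian of $F$ runs along the diagonal from $q$ to $q'$, then $k(q')k(q)^{-1}$ is parabolic, and we place the cone point $F$ at its fixed point. This develops the octahedron of $x$ to an ideal octahedron. Let $v(x)$ be its signed volume. It depends only on the four labels at $x$, and $|v(x)|\le4\vtet$.

Choosing $\Gamma$--equivariant frames on $\tX$ gives a labeling that is valid everywhere, called a \emph{geometric labeling}. Since a straightened fundamental cycle computes the volume \cite{neumann-yang}, it satisfies
\begin{equation}\label{eq:geometric}
\sum_x v(x)=\vol(K).
\end{equation}
In particular $\vol(K)\le4\vtet\,c$.

For a set $A$ of crossings, let $\N(A)$ be the set of crossings that share a face with a crossing of $A$. Let $\N^j$ denote the $j$--th iterate, with $\N^0(A)=A$. Our main technical result is the following.

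\begin{theorem}\label{Thm:main}
For every $\varepsilon>0$ there is an integer $R$ with the following property. Let $K$ be any hyperbolic link with a reduced alternating diagram, and let $A$ be any set of crossings. Then every labeling that is valid outside $A$ satisfies
\[ \sum_{x\notin A}v(x)\le\vol(K)+\varepsilon\,c(K)+4\vtet\,|\N^R(A)|. \]
\end{theorem}

When $A$ is empty, the labeling is a representation of $\Gamma$, and this is the known fact that the volume of a representation is at most $\vol(K)$ \cite{francaviglia}. When $A$ is nonempty, there is no representation to which that fact could be applied.

\subsection{Chains}
Let $V$ be the vertex set of the first cubical subdivision of $\tX$. A \emph{finite simplex} is a tuple of points of $V$. A \emph{cone simplex} $F*\tau$ consists of a cone point $F$ followed by a tuple $\tau$ in $V\cap F$. We use real alternating chains on these simplices, so a simplex with a repeated vertex is zero. Apart from the cone points themselves, nonzero simplices have trivial stabilizer in $\Gamma$.

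The \emph{size} $s(\sigma)$ is one plus the diameter of the set of vertices of $\sigma$ in $V$. The \emph{carrier} $Y(\sigma)$ of a finite simplex is the smallest convex subcomplex of $\tX$ containing it. The carrier of $F*\tau$ is the cone on the rectangle formed by the squares of $F$ that meet $Y(\tau)$. Carriers are contractible, and the carrier of a face of $\sigma$ lies in $Y(\sigma)$. Since a square is determined by its two hyperplanes, $Y(\sigma)$ contains at most $Cs(\sigma)^2$ squares.

Cycles are always taken modulo $\Gamma$. For a chain $z=\sum a_\sigma\sigma$, written with one simplex from each orbit, set
\[ \|z\|_j=\sum|a_\sigma|\,s(\sigma)^j,\qquad \|z\|=\|z\|_0. \]
For an oriented rectangle $Q$ with consecutive corners $q_0,\dots,q_3$, let $[Q]$ be the average of its two triangulations by a diagonal, and let $\langle Q\rangle$ be the $3$--simplex $(q_0,q_1,q_2,q_3)$. Then $\partial\langle Q\rangle$ is the difference of the two triangulations. Define a chain map $\psi$ on cellular chains of $\widehat X$ by sending vertices and edges to themselves, a square $Q$ to $[Q]$, and the cone on a cell $e$ to $F*\psi e$.

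Fix an equivariant map $r$ sending each $q\in V$ to a vertex of the smallest cell of $\tX$ containing $q$.

\begin{lemma}\label{Lem:chains}
There are an equivariant chain map $\varphi$ to the cellular chains of $\widehat X$, and an equivariant chain homotopy $\eta$ with ${\rm id}-\psi\varphi=\partial\eta+\eta\partial$, such that:
\begin{enumerate}
\item $\varphi\sigma$ and $\eta\sigma$ are supported in $Y(\sigma)$.
\item $\varphi$ vanishes on finite $3$--simplices. If $Q$ is a rectangular subcomplex of $F$, then $\varphi(F*[Q])$ is the sum of the pyramids on the squares of $Q$.
\item For every $3$--simplex $\sigma$ and $2$--simplex $\tau$, we have $\|\varphi\sigma\|\le Cs(\sigma)^2$ and $\|\eta\tau\|\le Cs(\tau)^2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Work with one simplex from each orbit. Set $\varphi(q)=r(q)$, and send $(q,q')$ to a geodesic edge path from $r(q)$ to $r(q')$. Send a finite triangle $\tau$ to the unique cellular $2$--chain with boundary $\varphi\partial\tau$. This chain lies in $Y(\tau)$, and has norm at most $Cs(\tau)^2$ by the quadratic isoperimetric inequality. Finite simplices of higher dimension go to zero. Set $\varphi(F*\tau)=F*\varphi\tau$, which makes sense because flats are convex.

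Let $\eta$ vanish on cone points. Otherwise define $\eta\sigma$ inductively, by coning the cycle $\sigma-\psi\varphi\sigma-\eta\partial\sigma$ from a vertex of $\sigma$ in $V$. The three properties follow.
\end{proof}

\section{Efficient cycles}\label{sec:efficient}

Let $v_\ell$ be the volume of the regular hyperbolic tetrahedron with side $\ell$. It increases to $\vtet$ as $\ell\to\infty$. The goal of this section is the following proposition.

\begin{proposition}\label{Prop:efficient}
Let $\ell\ge1$ and $\delta>0$. There are an integer $m>1/\delta$ and a $3$--cycle
\[ \hat z=z+\frac1{m^2}\sum_{F,Q}F*[Q] \]
such that $\varphi\hat z=\OO$, the chain $z$ consists of finite simplices, and
\[ \|z\|\le\frac{\vol(K)}{v_\ell}+\delta,\qquad\|z\|_1\le C\ell c. \]
The sum runs over the $2c$ orbits of pairs $(F,Q)$, where $Q$ is an $m\times m$ square subcomplex of $F$, oriented so that the cone on $Q$ is positive.
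\end{proposition}

We first need a map from $\HH^3$ to $V$ that is Lipschitz on average. Isotope the checkerboard surfaces to be totally geodesic in the cusps. For almost every $y\in\HH^3$, let $P(y)$ be the vertex of $\tX$ dual to the polyhedron containing $y$. Give the set of oriented geodesic segments $[y,y']$ of length $\ell$, modulo $\Gamma$, the Liouville measure of total mass $\vol(K)$.

\begin{lemma}\label{Lem:center}
There are a measurable equivariant map $u_0\colon\HH^3\to V$ and a number $r_0$, depending on $K$, such that:
\begin{enumerate}
\item If a lift of a checkerboard surface is farther than $r_0$ from $y$, then $u_0(y)$ and $P(y)$ lie strictly on the same side of its hyperplane.
\item For every $\ell$, $\int d(u_0(y),u_0(y'))\le C\ell c$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\hh$ be a half-space of $\tX$, and $\hh^*$ the opposite one. By (X3), the corresponding lift of a checkerboard surface has a Jordan curve as its limit set, with one complementary disk on each side of the lift. Let $U(\hh)$ be the union of the open half-spaces of $\HH^3$ whose ideal boundary lies in the disk on the side of $\hh$. Then
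\begin{equation}\label{eq:nested}
U(\hh)\cap U(\hh^*)=\emptyset,\qquad \hh\subset\kk\ \Longrightarrow\ U(\hh)\subset U(\kk).
\end{equation}
The sets $U(\hh)$ and $U(\hh^*)$ are the two components of the complement of the convex hull of the limit set. The lift is at finite Hausdorff distance from this hull, and there are only two orbits of lifts. So there is $r_0$ such that, if the lift is farther than $r_0$ from $y$ and $P(y)\in\hh$, then $y\in U(\hh)$.

Say that $\hh$ is \emph{allowed} at $y$ if $y\notin U(\hh^*)$. All but finitely many allowed half-spaces contain $P(y)$. Hence the maximal length $a_y(\hh)$ of a chain of allowed half-spaces contained in $\hh$ is finite. Put
\[ b_y(\hh)=a_y(\hh)-a_y(\hh^*). \]
If $\hh\subsetneq\kk$, then by \eqref{eq:nested} at least one of $\kk$ and $\hh^*$ is allowed. Therefore
\begin{equation}\label{eq:strict}
b_y(\kk)\ge b_y(\hh)+1.
\end{equation}
Also, if $y\in U(\hh)$, then $a_y(\hh^*)=0$ and $b_y(\hh)>0$.

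For each hyperplane choose a side with $b_y\ge0$. By \eqref{eq:strict}, the hyperplanes where there is a tie cross pairwise, and any half-space containing a chosen one is chosen. All but finitely many chosen sides contain $P(y)$. So each way of breaking the ties defines a vertex of $\tX$, and these vertices span a cell. Let $u_0(y)$ be its center. This gives (1).

Let $k$ be the number of half-spaces $\hh$ for which $U(\hh)$ contains exactly one of $y$ and $y'$. Then $|b_y-b_{y'}|\le k$. Suppose the positions of $u_0(y)$ and $u_0(y')$ relative to some hyperplane differ. Then one of its sides satisfies $b_y(\hh)\ge0\ge b_{y'}(\hh)$, so $0\le b_y(\hh)\le k$. The half-spaces of one color that arise in this way are nested, so by \eqref{eq:strict} there are at most $k+1$ of them. Since $u_0(y)=u_0(y')$ when $k=0$, we get $d(u_0(y),u_0(y'))\le4k$.

Finally, the boundary of the convex core of a quasifuchsian manifold is a hyperbolic surface in its path metric \cite{thurston,epstein-marden}. By (X3) and Gauss--Bonnet, the surfaces $\partial U(\hh)/{\rm Stab}(\hh)$, one for each orbit of half-spaces, have total area $4\pi(c-2)$. This holds whether or not the checkerboard surfaces are orientable. The segments of length $\ell$ that meet a surface have measure at most $\ell$ times its area. Hence $\int k\le4\pi\ell c$, which gives (2).
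\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:efficient}]
Fix an invariant family of disjoint horoballs in which the checkerboard surfaces are vertical planes. The \emph{depth} of a point is its distance from the complement of the horoballs. Identify each horosphere affinely with its flat $F=\R^2$, so that the vertical planes correspond to the hyperplanes. Integer translations of $F$ are then induced by isometries of $\HH^3$.

Let $t$ be large. In this proof, the constants in $O(\cdot)$ may depend on $K$ and $\ell$, but not on $t$. Choose an integer $m$, comparable to $e^t$, so that any two points of a horoball at distance at most $\ell$ and depth at most $t+\ell$ have vertical projections to $F$ at distance less than $m$. In each flat choose a coset of $m\Z^2$ in $\Z^2$, uniformly and independently. Define a random map $u$ as follows.
\begin{itemize}
\item If $y$ has depth at most $t$, let $u(y)=u_0(y)$.
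\item If $y$ has depth in $(t,t+\ell]$, let $u(y)$ be the point of the chosen coset nearest to the projection of $y$.
\item If $y$ has depth greater than $t+\ell$, let $u(y)$ be the cone point $F$.
\end{itemize}
The law of $u$ is equivariant.

Let $G$ be the full isometry group of $\HH^3$, with Haar measure giving $\Gamma\backslash G$ mass $\vol(K)$. Let $\Delta$ be the vertex tuple of a positively oriented regular tetrahedron of side $\ell$. Following Thurston \cite[Chapter 6]{thurston}, set
\[ z_u=\frac1{v_\ell}\int_{\Gamma\backslash G}{\rm sgn}(g)\,\EE\,[u(g\Delta)]\,dg. \]
If two vertices of $g\Delta$ are deeper than $t+\ell$, the integrand is zero. If exactly one is, the other three map to corners of a single $m\times m$ square of its flat. So $z_u$ is a finite sum of finite and cone simplices, and $\|z_u\|\le\vol(K)/v_\ell$. It is a cycle, because composing $g$ with the reflection in a face of $\Delta$ preserves that face and the measure, and changes the sign.

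We bound the $\|\cdot\|_1$ norm of the finite part of $z_u$. By Lemma~\ref{Lem:center}(2), edges with both ends of depth at most $t$ contribute at most $C\ell c$. The other edges arise from a set of $g$ of measure $O(e^{-2t})$. A ball of bounded radius at depth at most $t+\ell$ meets $O(e^t)$ lifts of the checkerboard surfaces. So by Lemma~\ref{Lem:center}(1), the images of these edges have length $O(e^t)$, and they contribute $O(e^{-t})$.

The cone part of $z_u$ at $F$ is $F*\theta_F$. Here $\theta_F$ is a cycle made of triangles spanned by corners of $m\times m$ squares. Its coefficients are $O(e^{-2t})$, and are invariant under integer translations. A diagonal of such a square occurs in just two of these triangles, so their coefficients agree. Therefore
\[ \theta_F=\sum_Q\bigl(\alpha_F[Q]+\beta_F\,\partial\langle Q\rangle\bigr),\qquad\beta_F=O(e^{-2t}). \]
Add the boundary of $\sum_{F,Q}\beta_F\,F*\langle Q\rangle$ to $z_u$. This removes the $\beta_F$ terms, and changes the finite part by a chain of $\|\cdot\|_1$ norm $O(e^{-t})$. We obtain a cycle $\hat z=z+\sum\alpha_F\,F*[Q]$, and $z$ satisfies the required bounds when $t$ is large.

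It remains to find $\alpha_F$. By Lemma~\ref{Lem:chains}(2), each pyramid at $F$ has coefficient $m^2\alpha_F$ in the cycle $\varphi\hat z$. Thus $\varphi\hat z=\kappa\OO$, with $\kappa=m^2\alpha_F$ for every $F$. Develop $\widehat X$ by a geometric labeling, placing $q\in V$ where $r(q)$ is placed. Signed volume is a bounded invariant cocycle on $4$--tuples in $\HH^3\cup\partial\HH^3$. Since $z_u$ is homologous to $\psi\varphi\hat z$, its volume is $\kappa\vol(K)$ by \eqref{eq:geometric}.

On the other hand, the prism operator between $y$ and the developed image of $u(y)$ shows that the expected volume of $u(g\Delta)$ differs from the volume of $g\Delta$ by the coboundary of a bounded $\Gamma$--invariant cochain. This coboundary integrates to zero, by the same reflections as before. So the volume of $z_u$ is $\vol(K)$, and $\kappa=1$.
\end{proof}

\section{Random subdivision}\label{sec:subdivision}

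Proposition~\ref{Prop:efficient} controls only the first moment of the size. To prove Theorem~\ref{Thm:main}, we need the fourth moment.

\begin{proposition}\label{Prop:short}
For every $\varepsilon>0$ there is a constant $B$, independent of $K$, and for every $K$ a $3$--cycle $\zeta$, such that
\[ \varphi\zeta=\OO,\qquad\vtet\|\zeta\|\le\vol(K)+\varepsilon c,\qquad\|\zeta\|_4\le Bc. \]
\end{proposition}

For a convex subcomplex $Z$ of the subdivision of $\tX$, let $\pi_Z\colon V\to V\cap Z$ be nearest point projection. In each coordinate, it is nearest point projection to the image of $Z$ in $T_i$. If $Z$ and $Z'$ meet, then $\pi_Z\pi_{Z'}=\pi_{Z\cap Z'}$. For a hyperplane $w$ with closed half-spaces $w^\pm$, define a chain map on finite simplices by
\[ S_w=\pi_{w^+}+\pi_{w^-}-\pi_w. \]
Say that $w$ \emph{cuts} $\sigma$ if $\sigma$ has vertices strictly on both sides of $w$. If so, $S_w\sigma$ is supported in the convex hull of $\sigma$. If not, $S_w\sigma=\sigma$.

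These maps commute. This is clear for crossing hyperplanes. For disjoint hyperplanes, with $w'\subset w^+$ and $w\subset w'^-$, both compositions equal
\[ \pi_{w^-}-\pi_w+\pi_{w^+\cap w'^-}-\pi_{w'}+\pi_{w'^+}. \]

Fix $0<p<1/2$, and select each hyperplane of $\tX$ independently with probability $p$. Let $\Phi$ be the product of the $S_w$ over the selected hyperplanes. On each simplex only finitely many factors act, so $\Phi$ is a chain map. Extend it by $\Phi(F*\tau)=F*\Phi\tau$. The expectation $\overline\Phi=\EE\,\Phi$ is an equivariant chain map, and $\overline\Phi\sigma$ is supported in $Y(\sigma)$. By the acyclic carrier theorem, $\varphi\overline\Phi$ is equivariantly chain homotopic to $\varphi$. As $\widehat X$ has no $4$--cells,
\begin{equation}\label{eq:class}
\varphi\overline\Phi\hat z=\varphi\hat z\quad\text{for every $3$--cycle }\hat z.
\end{equation}

Call a finite $3$--simplex \emph{rectangular} if its vertex set has the form $\{a,a'\}\times\{b,b'\}\subset T_1\times T_2$.

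\begin{lemma}\label{Lem:pieces}
Let $\sigma$ be a finite $3$--simplex of size $s$. Then
\[ \overline\Phi\sigma=p_\sigma\sigma+\sigma'+\sigma'', \]
where $0\le p_\sigma\le1$, the chain $\sigma''$ is a combination of rectangular simplices, and
\[ 1-p_\sigma\le Cps,\quad p_\sigma s^4\le Cp^{-4},\quad\|\sigma'\|\le Cps,\quad\|\sigma'\|_4\le Cp^{-4}s. \]
\end{lemma}

\begin{proof}
The number of hyperplanes that cut $\sigma$ lies between $s-3$ and $Cs$. Let $k$ be the number of these that are selected, so that $\EE\,k\le Cps$. Let $p_\sigma$ be the probability that $k=0$, in which case $\Phi\sigma=\sigma$. The first two estimates follow.

Suppose $k\ge1$. The vertices of $\sigma$ span a subtree of each $T_i$. The $k$ hyperplanes give $k$ cut points, which divide these two subtrees into closed subtrees. Call the closed subtrees and the cut points \emph{pieces}. There are $2k+2$ pieces in all. Expanding the product over the hyperplanes of one color, and then of the other, writes $\Phi\sigma$ as a signed sum of projections $\pi_Z\sigma$. Each $Z$ is a convex subset of $I\times J$, for pieces $I\subset T_1$ and $J\subset T_2$, and each pair $(I,J)$ is used at most once.

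Call a piece \emph{special} if it contains the image of a vertex of $\sigma$, or a branch point of the spanned subtree. Each tree has at most $6$ such points, hence at most $18$ special pieces. A piece that is not special is a point or an arc, and projection to any subarc of it sends the four vertices to the ends of that subarc. So if neither $I$ nor $J$ is special, $\pi_Z\sigma$ is zero or rectangular. Let $\sigma''$ be the expectation of the sum of these terms, and $\sigma'$ that of the other terms, both on the event $k\ge1$.

There are at most $18(2k+2)\le72k$ other terms, so $\|\sigma'\|\le Cps$. Each has size at most $1+|I|+|J|$, where $|\cdot|$ is total length. The pieces containing a given point are covered by four paths leaving that point, each stopped at the next cut point. So their total length has fourth moment at most $Cp^{-4}$. A special piece contains one of $12$ given points, and every piece contains one of the at most $Cs$ vertices of the subdivided subtrees. Summing over pairs of such points gives $\|\sigma'\|_4\le Cp^{-4}s$.
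\end{proof}

The lemma gives no bound on $\sigma''$, whose norm can be of order $(ps)^2$. However, these terms must cancel in a cycle.

\begin{lemma}\label{Lem:rectangles}
If $y$ is a combination of rectangular simplices modulo $\Gamma$, then $\|\partial y\|_j=4\|y\|_j$ for every $j$.
\end{lemma}

\begin{proof}
Any three vertices of a rectangular simplex determine the fourth, and stabilizers are trivial. So the faces of rectangular simplices taken from distinct orbits all lie in distinct orbits. Each face contains two opposite corners, and so has the same size as the simplex.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{Prop:short}]
Take $\hat z$ from Proposition~\ref{Prop:efficient} with $\delta=p$, and set $\zeta=\overline\Phi\hat z$. By \eqref{eq:class}, $\varphi\zeta=\OO$.

Let $\theta=m^{-2}\sum_{F,Q}[Q]$, so that $\partial z=-\theta$ and $\|\theta\|\le4c/m^2\le4p^2c$. Directly from the definition, $\Phi[Q]=\sum[Q']$, where $Q'$ runs over the rectangles into which the selected hyperplanes divide $Q$. The expected number of these is $(1+pm)^2$. The rectangle containing a given vertex of $Q$ has size with fourth moment at most $Cp^{-4}$. Hence
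\begin{equation}\label{eq:theta}
\|\overline\Phi\theta\|\le Cp^2c,\qquad\|\overline\Phi\theta\|_4\le Cp^{-4}c,
\end{equation}
and the same bounds hold for the cone part of $\zeta$.

Write $\overline\Phi z=Z_0+Z_1+Z_2$ according to the three terms of Lemma~\ref{Lem:pieces}. Since $\|z\|_1\le C\ell c$,
\[ \|Z_0\|\le\|z\|,\qquad\|z-Z_0\|+\|Z_1\|\le Cp\ell c,\qquad\|Z_0\|_4+\|Z_1\|_4\le Cp^{-4}\ell c. \]
Because $\overline\Phi$ is a chain map,
\[ \partial Z_2=-\overline\Phi\theta-\partial Z_0-\partial Z_1=\theta-\overline\Phi\theta+\partial(z-Z_0)-\partial Z_1. \]
Apply Lemma~\ref{Lem:rectangles} and \eqref{eq:theta}. The first expression gives $\|Z_2\|_4\le Cp^{-4}\ell c$, and the second gives $\|Z_2\|\le Cp\ell c$. Altogether,
\[ \|\zeta\|\le\frac{\vol(K)}{v_\ell}+Cp\ell c,\qquad\|\zeta\|_4\le Cp^{-4}\ell c. \]
Since $\vol(K)\le4\vtet c$, it suffices to choose $\ell$ large and then $p$ small, in terms of $\varepsilon$ alone.
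\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:main}]
Let $\zeta=\sum a_\sigma\sigma$ and $B$ be given by Proposition~\ref{Prop:short} for $\varepsilon/2$. Fix $\rho\in\{0,\dots,R-1\}$. Call a crossing \emph{outer} if it lies in $\N^\rho(A)$, \emph{inner} if it lies outside $\N^{\rho+1}(A)$, and \emph{mixed} otherwise. Change the label of every face at an outer crossing to the identity. An inner crossing shares no face with an outer one, so its labels are unchanged. Thus \eqref{eq:relation} holds at every crossing that is not mixed.

Call a simplex \emph{good} if its carrier contains no square over a mixed crossing, and \emph{bad} otherwise. Faces of good simplices are good. A crossing is mixed for at most one value of $\rho$, so $\sigma$ is bad for at most $Cs(\sigma)^2$ values. We may therefore choose $\rho$ so that
\begin{equation}\label{eq:bad}
\sum_{\sigma\text{ bad}}|a_\sigma|\,s(\sigma)^2\le\frac{C\|\zeta\|_4}R\le\frac{CBc}R.
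\end{equation}

We develop the carrier $Y$ of each good simplex, placing $q\in V$ where $r(q)$ is placed. If $Y$ is a cone on a rectangle of $F$, we must also place the cone point. The squares of the rectangle are all inner or all outer. If they are outer, all their vertices are placed at one point, and we place $F$ there as well. If they are inner, each square gives a parabolic element. For two squares sharing an edge, the two meridian diagonals join the ends of some edge to the ends of its meridian translate. These two edges carry the same label, so the two parabolic elements are equal. We place $F$ at their fixed point.

Signed volume now defines a cocycle $\Vol_Y$ on simplices with vertices in $Y$, bounded by $\vtet$. These cocycles are compatible with $\Gamma$ and with inclusions of carriers.

Define a cellular $3$--cochain $\alpha$ as follows. On a pyramid over an inner crossing, it is the signed volume of the developed pyramid. On all other pyramids it is zero. Define a $2$--cochain by $\beta(\tau)=\Vol_{Y(\tau)}(\eta\tau)$ if $\tau$ is good, and $\beta(\tau)=0$ if $\tau$ is bad. Set
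\[ \omega(\sigma)=\alpha(\varphi\sigma)+\beta(\partial\sigma). \]
By Lemma~\ref{Lem:chains}(3), $|\omega(\sigma)|\le Cs(\sigma)^2$ for every $\sigma$. If $\sigma$ is good, apply $\Vol_{Y(\sigma)}$ to the identity $\sigma=\psi\varphi\sigma+\eta\partial\sigma+\partial\eta\sigma$. This gives $\omega(\sigma)=\Vol_{Y(\sigma)}(\sigma)$, so $|\omega(\sigma)|\le\vtet$. Since $\zeta$ is a cycle with $\varphi\zeta=\OO$, we conclude from \eqref{eq:bad} that
\[ \sum_{x\text{ inner}}v(x)=\alpha(\OO)=\omega(\zeta)\le\vtet\|\zeta\|+\frac{CBc}R. \]
For $R$ large in terms of $\varepsilon$, the right side is at most $\vol(K)+\varepsilon c$. Every remaining crossing outside $A$ lies in $\N^R(A)$, and contributes at most $4\vtet$.
\end{proof}

\section{Proof of the Volume Density Conjecture}\label{sec:VDC}

We keep the conventions of \cite{ckp:bal}. The biperiodic link $\LL$ is invariant under a lattice $\Lambda$. The quotient $L=\LL/\Lambda$ has a reduced alternating diagram on the torus, with $c(L)$ crossings and with faces that are disks. Write $\vol(L)=\vol((T^2\times I)-L)$. Alternating links in $S^3$ are given by reduced alternating diagrams, and $G(\cdot)$ denotes the projection graph.

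F{\o}lner convergence $K_n\toF\LL$ is defined in \cite[Definition 6.1]{ckp:bal}. We use only the following part of the definition. There are finite induced subgraphs $G_n\subset G(\LL)$, which are also plane subgraphs of $G(K_n)$, such that
\[ |\partial G_n|/|G_n|\to0\qquad\text{and}\qquad|G_n|/c(K_n)\to1. \]
Here $|\cdot|$ counts vertices, and $\partial G_n$ is the set of vertices of $G_n$ having a neighbor in $G(\LL)$ outside $G_n$.

\begin{theorem}\label{Thm:VDC}
Let $\LL$ be a biperiodic alternating link whose quotient $L$ is hyperbolic. If $K_n$ are hyperbolic alternating links with $K_n\toF\LL$, then
\[ \lim_{n\to\infty}\frac{\vol(K_n)}{c(K_n)}=\frac{\vol(L)}{c(L)}. \]
\end{theorem}

\begin{proof}
Write $c_n=c(K_n)$. Let $A_n$ be the set of crossings of $K_n$ that lie outside $G_n$ or in $\partial G_n$, so that $|A_n|=o(c_n)$. Let $D$ be the largest degree of a face of $\LL$. A face of $K_n$ that misses $A_n$ is a face of $\LL$. On a face that meets $A_n$, every crossing is within $D$ edges of $A_n$. So $\N^j(A_n)$ lies within $jD$ edges of $A_n$, and
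\begin{equation}\label{eq:small}
|\N^j(A_n)|=o(c_n)\quad\text{for each fixed }j.
\end{equation}

Let $G'$ be a component of $G_n$. Pair any two $\Lambda$--orbits of crossings equivariantly. A pair with exactly one member in $G'$ lies at bounded distance from $\partial G'$. Hence each orbit has
\begin{equation}\label{eq:equi}
|G'|/c(L)+O(|\partial G'|)
\end{equation}
vertices in $G'$. Since both diagrams are alternating, the part of $K_n$ over $G'$ is a copy of part of $\LL$ or of its mirror image. Mirror images have the same volume, and below we use whichever one is appropriate for each component.

\emph{Lower bound.} The holonomy of $(T^2\times I)-L$ gives a labeling of the faces of $\LL$, just as in Section~\ref{sec:squares}. Choose the frames so that the upper and lower vertices are placed at the parabolic points of the cusps $T^2\times\{\pm1\}$. Then the developed octahedra are the straightened octahedra of $(T^2\times I)-L$. So $v(x)$ is $\Lambda$--periodic, and its sum over a fundamental domain is $\vol(L)$.

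Copy these labels to the faces of $K_n$ that miss $A_n$, and label the other faces arbitrarily. The result is valid outside $\N(A_n)$. By \eqref{eq:small}, \eqref{eq:equi} and Theorem~\ref{Thm:main}, for every $\varepsilon>0$,
\[ \frac{\vol(L)}{c(L)}\,c_n-o(c_n)\le\sum_{x\notin\N(A_n)}v(x)\le\vol(K_n)+\varepsilon c_n+o(c_n). \]

\emph{Upper bound.} We use the theorem of Gromov and Thurston that $\vtet$ times the relative simplicial volume of a hyperbolic link exterior is its volume \cite[Chapter 6]{thurston}. Let $E$ be the compact exterior of $L$ in $T^2\times[-1,1]$, and $E_n$ that of $K_n$ in $S^2\times[-1,1]$. The dual of the diagram divides each into standard blocks, one per crossing. Triangulate the standard block symmetrically, and subdivide barycentrically. This gives relative fundamental cycles $\tau$ of $E$ and $\tau_n$ of $E_n$. Choose a singular $4$--chain $w$ in $E$ with
\[ \|\tau+\partial w\|\le\vol(L)/\vtet+\varepsilon \]
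in the relative chain complex.

Choose a lift $\tilde w$ of $w$ to the exterior of $\LL$. It meets finitely many blocks. Copy into $E_n$ every $\Lambda$--translate of $\tilde w$ that meets only blocks of crossings in $G_n-\N(A_n)$, with the sign given by the orientation. Let $w_n$ be the sum of the copies. Then $\tau_n+\partial w_n$ is a relative fundamental cycle of $E_n$. Away from a bounded neighborhood of $A_n$, it agrees with the periodic lift of $\tau+\partial w$. Within that neighborhood it has bounded norm per crossing. By \eqref{eq:equi},
\[ \|\tau_n+\partial w_n\|\le\frac{c_n}{c(L)}\Bigl(\frac{\vol(L)}{\vtet}+\varepsilon\Bigr)+o(c_n). \]
Collapsing each boundary sphere of $E_n$ to a point gives a relative fundamental cycle for the exterior of $K_n$ in $S^3$. Hence $\vol(K_n)\le\vtet\|\tau_n+\partial w_n\|$.

Letting $\varepsilon\to0$ in both bounds completes the proof.
\end{proof}

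Let $m(p)$ be the Mahler measure of the characteristic polynomial of the toroidal dimer model of $L$. Champanerkar and Kofman \cite{ck} proved that $K_n\toF\LL$ implies $\log\det(K_n)/c(K_n)\to m(p)/c(L)$. Combining this with Theorem~\ref{Thm:VDC} gives the following.

\begin{corollary}
Let $K_n$ and $L$ be as in Theorem~\ref{Thm:VDC}. If $\vol(L)<2\pi m(p)$, then the Vol-Det inequality $\vol(K_n)<2\pi\log\det(K_n)$ holds for all large $n$. If $\vol(L)>2\pi m(p)$, then it fails for all large $n$.
\end{corollary}

The first statement was known with $\vol(L)$ replaced by its upper bound from regular bipyramids \cite{ckl}. We do not address whether $\vol(L)\le2\pi m(p)$ always holds.

\section{Local limits and random alternating links}\label{sec:local}

\begin{definition}
A sequence of diagrams with crossing numbers tending to infinity \emph{converges locally} if, for each $j$, the isomorphism type of the ball of radius $j$ about a uniformly random crossing converges in distribution. Isomorphisms must preserve the cyclic order and the overstrand at each crossing. The limit has \emph{finite faces} if the limiting proportion of crossings on faces of degree greater than $D$ tends to zero as $D\to\infty$.
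\end{definition}

\begin{theorem}\label{Thm:local}
Let $K_n$ be hyperbolic links whose reduced alternating diagrams converge locally to a limit with finite faces. Then $\vol(K_n)/c(K_n)$ converges, and its limit depends only on the local limit of the diagrams.
\end{theorem}

We use the following theorem of Newman and Sohler \cite{newman-sohler}; see also \cite{elek}. They prove it for every hyperfinite class of graphs.

\begin{theorem}[\cite{newman-sohler}]\label{Thm:NS}
For every degree bound and every $\delta>0$, there are $j$ and $\delta'>0$ with the following property. Suppose two simple planar graphs satisfy the degree bound and have the same large number $N$ of vertices. If their distributions of balls of radius $j$ are within $\delta'$, then they become isomorphic after adding or deleting at most $\delta N$ edges.
\end{theorem}

This applies to diagrams by a standard encoding. Replace each crossing by a $4$--cycle. Then subdivide the edges and attach pendant paths, in a fixed pattern that records the type of each edge, the cyclic order and the overstrand. The result is a simple planar graph of bounded degree, with a fixed number of vertices per crossing, from which the diagram can be read off locally.

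\begin{proof}[Proof of Theorem~\ref{Thm:local}]
Fix $\varepsilon>0$, and take $R$ from Theorem~\ref{Thm:main}. Write $c_n=c(K_n)$. Let $H$ be the disjoint union of $c_m$ copies of the diagram of $K_n$, and $H'$ that of $c_n$ copies of the diagram of $K_m$. Both have $N=c_mc_n$ crossings.

For any set $A$ of crossings of $H$ and any $D$, the number $|\N(A)|$ is at most $4D|A|$ plus the number of crossings on faces of degree greater than $D$. As the limit has finite faces, the last number is an arbitrarily small proportion of $N$ for large $D$, uniformly in $n$. Iterating $R+1$ times, we find $\delta>0$, independent of $m$ and $n$, such that
\[ |A|\le\delta N\quad\Longrightarrow\quad|\N^{R+1}(A)|\le\varepsilon N. \]

Let $m$ and $n$ be large. By Theorem~\ref{Thm:NS}, there is a set $A$ with $|A|\le\delta N$ such that the crossings of $H$ outside $A$, with their incident edges, embed in $H'$ as a subdiagram. Faces that miss $A$ map to faces. Pull back geometric labelings from $H'$ to these faces. The result is valid outside $\N(A)$. By \eqref{eq:geometric}, and Theorem~\ref{Thm:main} applied to each component of $H$,
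\[ c_n\vol(K_m)-4\vtet\varepsilon N\le\sum_{x\notin\N(A)}v(x)\le c_m\vol(K_n)+\varepsilon N+4\vtet\varepsilon N. \]
Divide by $N$ and exchange the roles of $m$ and $n$. This shows that the volume densities form a Cauchy sequence. Interleaving two sequences with the same local limit proves the last statement.
\end{proof}

\begin{proposition}\label{Prop:sharp}
Theorem~\ref{Thm:local} is false without the hypothesis of finite faces.
\end{proposition}

\begin{proof}
Let $W_n$ be the closure of the $4$--braid $(\sigma_2^{-1}\sigma_1\sigma_3)^n$. Let $P_n$ be the plat closure of $(\sigma_2^{-1}\sigma_1\sigma_3)^n\sigma_2^{-1}$. For large $n$, both are reduced alternating diagrams of hyperbolic links. Both sequences converge locally to the same infinite braid.

The link $W_n$ is the weaving link $W(4,n)$, with $3n$ crossings. By \cite[Theorem 1.1]{ckp:weaving}, $\vol(W_n)\ge2\voct\,n\,(1-4\pi^2/n^2)^{3/2}$ for $n\ge7$. The link $P_n$ is two-bridge, so its complement has an ideal triangulation with $2(c(P_n)-3)$ tetrahedra \cite{sakuma-weeks}. Therefore
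\[ \limsup\frac{\vol(P_n)}{c(P_n)}\le2\vtet<2.03<2.44<\frac{2\voct}3\le\liminf\frac{\vol(W_n)}{c(W_n)}. \]
Interleaving the two sequences gives a counterexample.
\end{proof}

Finally, following \cite{obeidin}, choose a rooted, prime, reduced alternating diagram with $n$ crossings uniformly at random. Let $\Vol_n$ be the volume of its link, or zero if the link is not hyperbolic.

\begin{theorem}\label{Thm:random}
There is a constant $\nu>0$ such that $\Vol_n/n\to\nu$ in probability and $\EE[\Vol_n]/n\to\nu$.
\end{theorem}

\begin{proof}
These diagrams are the medial graphs of rooted nonseparable planar maps with $n$ edges, and all but two of them are hyperbolic \cite{obeidin}. Volume is unchanged by mirror image, so we may fix the crossings by the checkerboard coloring. Stufler \cite[Theorem 1.3]{stufler} proved that, for the uniform nonseparable map, the empirical distribution of neighborhoods of corners converges in probability to the law of a locally finite infinite map. A ball in the diagram is determined by a ball in the map. So the ball statistics of the diagrams converge in probability to a deterministic limit.

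The faces of the diagram correspond to the vertices and faces of the map. The degree of the vertex at a random corner is tight, because the limit is locally finite. Duality preserves the uniform distribution, so the degree of the face at a random corner is tight as well. Hence the limit has finite faces.

Every subsequence has a further subsequence along which the ball statistics converge almost surely. By Theorem~\ref{Thm:local}, $\Vol_n/n$ then converges almost surely to a constant $\nu$ that does not depend on the subsequence. So $\Vol_n/n\to\nu$ in probability. The expectations converge because $\Vol_n/n\le4\vtet$, and $\nu>0$ by the lower bound in \cite{obeidin}.
\end{proof}

Obeidin's experiments suggest that $\nu$ is close to $2.5$. Our proof does not determine $\nu$, and we have not established a rate of convergence in Theorem~\ref{Thm:VDC}.

\begin{question}
In Theorem~\ref{Thm:VDC}, is the difference between $\vol(K_n)$ and $c(K_n)\vol(L)/c(L)$ bounded by a constant, depending on $L$, times $c(K_n)-|G_n|+|\partial G_n|$?
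\end{question}

\begin{thebibliography}{99}

\bibitem{adams} C. Adams, \emph{Noncompact Fuchsian and quasi-Fuchsian surfaces in hyperbolic 3-manifolds}, Algebr. Geom. Topol. 7 (2007), 565--582.

\bibitem{agol} I. Agol, \emph{Lower bounds on volumes of hyperbolic Haken 3-manifolds}, arXiv:math/9906182.

\bibitem{bs} I. Benjamini and O. Schramm, \emph{Recurrence of distributional limits of finite planar graphs}, Electron. J. Probab. 6 (2001).

\bibitem{bh} M. Bridson and A. Haefliger, \emph{Metric spaces of non-positive curvature}, Springer, 1999.

\bibitem{ck} A. Champanerkar and I. Kofman, \emph{Determinant density and biperiodic alternating links}, New York J. Math. 22 (2016).

\bibitem{ckl} A. Champanerkar, I. Kofman and M. Lal\'in, \emph{Mahler measure and the Vol-Det Conjecture}, J. London Math. Soc. 99 (2019), 872--900.

\bibitem{ckp:gmax} A. Champanerkar, I. Kofman and J. Purcell, \emph{Geometrically and diagrammatically maximal knots}, J. London Math. Soc. 94 (2016), 883--908.

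\bibitem{ckp:weaving} A. Champanerkar, I. Kofman and J. Purcell, \emph{Volume bounds for weaving knots}, Algebr. Geom. Topol. 16 (2016).

\bibitem{ckp:bal} A. Champanerkar, I. Kofman and J. Purcell, \emph{Geometry of biperiodic alternating links}, J. London Math. Soc. 99 (2019), 807--830.

\bibitem{ckp:right} A. Champanerkar, I. Kofman and J. Purcell, \emph{Right-angled polyhedra and alternating links}, arXiv:1910.13131.

\bibitem{elek} G. Elek, \emph{Finite graphs and amenability}, J. Funct. Anal. 263 (2012).

\bibitem{epstein-marden} D. Epstein and A. Marden, \emph{Convex hulls in hyperbolic space, a theorem of Sullivan, and measured pleated surfaces}, London Math. Soc. Lecture Note Ser. 111, 1987.

\bibitem{francaviglia} S. Francaviglia, \emph{Hyperbolic volume of representations of fundamental groups of cusped 3-manifolds}, Int. Math. Res. Not. (2004).

\bibitem{fkp} D. Futer, E. Kalfagianni and J. Purcell, \emph{Quasifuchsian state surfaces}, Trans. Amer. Math. Soc. 366 (2014).

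\bibitem{inoue-kabaya} A. Inoue and Y. Kabaya, \emph{Quandle homology and complex volume}, Geom. Dedicata 171 (2014).

\bibitem{kwon} A. Kwon, \emph{Fully augmented links in the thickened torus}, Algebr. Geom. Topol. 25 (2025), 1411--1432.

\bibitem{lackenby} M. Lackenby, \emph{The volume of hyperbolic alternating link complements}, with an appendix by I. Agol and D. Thurston, Proc. London Math. Soc. 88 (2004).

\bibitem{menasco} W. Menasco, \emph{Closed incompressible surfaces in alternating knot and link complements}, Topology 23 (1984).

\bibitem{neumann-yang} W. Neumann and J. Yang, \emph{Bloch invariants of hyperbolic 3-manifolds}, Duke Math. J. 96 (1999).

\bibitem{newman-sohler} I. Newman and C. Sohler, \emph{Every property of hyperfinite graphs is testable}, SIAM J. Comput. 42 (2013).

\bibitem{obeidin} M. Obeidin, \emph{Volumes of random alternating link diagrams}, arXiv:1611.04944.

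\bibitem{sageev} M. Sageev, \emph{Ends of group pairs and non-positively curved cube complexes}, Proc. London Math. Soc. 71 (1995).

\bibitem{sakai-sakuma} S. Sakai and M. Sakuma, \emph{Two-parabolic-generator subgroups of hyperbolic 3-manifold groups}, arXiv:2302.11031.

\bibitem{sakuma-weeks} M. Sakuma and J. Weeks, \emph{Examples of canonical decompositions of hyperbolic link complements}, Japan. J. Math. 21 (1995).

\bibitem{sakuma-yokota} M. Sakuma and Y. Yokota, \emph{An application of non-positively curved cubings of alternating links}, arXiv:1612.06973.

\bibitem{stufler} B. Stufler, \emph{Local convergence of random planar graphs}, J. Eur. Math. Soc. 25 (2023); arXiv:1908.04850.

\bibitem{thurston} W. Thurston, \emph{The geometry and topology of three-manifolds}, Princeton lecture notes, 1979.

\end{thebibliography}

\end{document}
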